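# A Deterministic Distributed Algorithm for Exact Single Source Shortest Paths in Sublinear Rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We present a deterministic algorithm for exact single source shortest paths (SSSP) in the CONGEST model, for directed graphs with polynomially bounded non-negative integer weights (including zero weights). On an $n$-node network of diameter $D$ it runs in
$$n^{o(1)}\cdot\min\{\sqrt{nD},\ \sqrt n\,D^{1/4}+n^{3/5}+D\}$$
rounds. To our knowledge this is the first deterministic improvement on the $O(n)$ rounds of the Bellman–Ford algorithm, even for undirected graphs. It matches the $\tilde\Omega(\sqrt n+D)$ lower bound up to an $n^{o(1)}$ factor when $D=n^{o(1)}$ and when $D\ge n^{2/3}$. The main ingredient is a deterministic replacement for the random sample of vertices that earlier sublinear algorithms use to break up long paths.

## 1 Introduction

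Exact shortest path computation is a central problem in the CONGEST model (described in Section 1.2), and its fastest known algorithms are randomized. Agarwal and Ramachandran [AR18, AR20], and their work with King and Pontecorvi [ARKP18], studied how far one can get deterministically. Their algorithms improve on Bellman–Ford when there are many sources. For instance, the pipelined algorithm in [AR18] handles $k$ sources and distances at most $\Delta$ in $2\sqrt{\Delta kn}+n+k$ rounds.

All of these bounds are at least $n$, even for one source. Randomized algorithms solve SSSP in $\tilde O(\sqrt n)$ rounds when $D$ is polylogarithmic [FN18]. The best deterministic algorithm has remained Bellman–Ford, with $O(n)$ rounds, even on networks of small diameter (see [Aga23, Section 1.4]).

The obstacle is one sampling step. A random set of $\tilde O(n/h)$ vertices meets a fixed shortest path once every $h$ edges, although the path is unknown [UY91]. The deterministic blocker sets in [ARKP18, AR20] serve the same purpose, but they are built from the $h$-hop paths of all $n$ sources, and computing those paths already takes a linear number of rounds. In this paper we construct such a set without computing these paths.

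### 1.1 Our Results

Logarithms are to base 2. Throughout,
$$p=\lceil\sqrt{\log n\log\log n}\,\rceil,\qquad \lambda=2^p,$$
and $O^*(\cdot)$ hides a factor $\lambda^{O(1)}=n^{o(1)}$. In particular, $(\log n)^{O(\log_\lambda n)}=O^*(1)$.

**Exact SSSP.** Our main result is the following.

**Theorem 1.1.** *Let $G$ be a directed or undirected graph with non-negative integer edge weights bounded by a polynomial in $n$. The exact distances from a given source, and a shortest path tree, can be computed deterministically in the CONGEST model within each of the following bounds.*

*(i) $O^*(\sqrt{nD})$ rounds.*

*(ii) $O^*(\sqrt n\,D^{1/4}+n^{3/5}+D)$ rounds.*

Up to the $n^{o(1)}$ factor, these are the two randomized bounds of Forster and Nanongkai [FN18]. Bound (ii) is always $O^*(n^{2/3}+D)$. It therefore improves on Bellman–Ford by a polynomial factor whenever $D\le n^{1-\Omega(1)}$.

**Hub Sets.** Call a vertex set $Z$ a *$(B,\epsilon)$-hub set* if the following holds whenever $v$ is reachable from $u$: some $u$–$v$ walk of weight at most $(1+\epsilon)d(u,v)$ can be cut, at vertices of $Z$, into subwalks of at most $B$ edges each. Theorem 1.1 rests on the next result.

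**Theorem 1.2.** *Let $G$ be a directed graph with polynomially bounded positive integer weights, let $1\le h\le n$ be an integer, and let $1/n\le\epsilon\le1$. An $(O^*(h/\epsilon),\epsilon)$-hub set of size $O^*(n/h)$ can be computed deterministically in $O^*(h/\epsilon+n/h+D)$ rounds.*

One hub set serves all sources, so we also obtain a result for the $k$-source problem ($k$-SSP).

**Corollary 1.3.** *For graphs as in Theorem 1.1, constant $\epsilon>0$ and $k\ge n^{1/3}$, $(1+\epsilon)$-approximate $k$-SSP can be computed deterministically in $O^*(\sqrt{nk}+D)$ rounds.*

### 1.2 Congest Model

The network is a connected undirected graph with $n$ nodes and hop diameter $D$. Nodes have distinct $O(\log n)$-bit identifiers, and local computation is free. In each synchronous round, a link carries one *word* of $O(\log n)$ bits in each direction.

The input graph $G=(V,E,w)$ has the nodes as its vertices, and each of its edges joins two linked nodes. A node initially knows its incoming and outgoing edges and their weights. At the end it must know its distance from the source and its parent in the tree. As in [ARKP18, FN18], and unlike [AR18], we use links in both directions.

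We assume that $n$ exceeds a suitable constant and that $G$ has no loops or parallel edges. In $O(D)$ rounds the nodes build a BFS tree of the network and learn $n$, an upper bound $W\ge1$ on the weights, and $D$ up to a factor of 2.

### 1.3 Related Work

**Randomized SSSP.** The $\tilde\Omega(\sqrt n+D)$ lower bound holds even for randomized algorithms on networks of logarithmic diameter [PR00, DHK+12]. Elkin [Elk17] gave the first sublinear exact algorithm, and improvements followed in [GL18, FN18, CM20]. The bound $\tilde O(\sqrt n+D+n^{2/5+o(1)}D^{2/5})$ was obtained in [CF23, RHM+23], building on [CFR21]. For intermediate $D$, the last of these randomized bounds remain better than ours.

**Deterministic Algorithms.** Near-optimal deterministic algorithms are known for *approximate* SSSP in *undirected* graphs [HKN16, RGH+22]. They do not give exact distances, because the known reductions from exact to approximate distances produce directed instances. For all pairs, [AR20] gives $\tilde O(n^{4/3})$ rounds deterministically, and [BN19] gives $\tilde O(n)$ rounds with randomization.

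**Techniques We Build On.** We use the pipelining of Lenzen and Peleg [LP13], the rounding and skeleton graphs of [Nan14, FN18], and the reduction from exact to approximate distances of [KS97, CF23, RHM+23].

Covering short paths by an ordered list of overlapping sets is due to Haeupler, Jiang and Saranurak [HJS25]. A related decomposition is due to Li [Li25]. Both are sequential, and we give a distributed construction.

Computing a sparser hub set from a denser one goes back to [Zwi02, KS21], and pairwise independence is used for blocker sets in [AR20]. Kogan and Parter [KP26] use blocks of an ordered decomposition to build shortcuts in parallel.

Our flow procedure uses Sherman's regularizer [She17], which has been applied to transport problems in [JST19, AJJST22, GKZ25]. We give a variant whose iterations need no global communication.

## 2 Overview of the $O^*(\sqrt{nD})$ Algorithm for SSSP

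Suppose we have a hub set of size about $n/h$. We can then approximate the $h$-hop distances between hubs by pipelining, and run Dijkstra's algorithm on the hubs at $O(D)$ rounds per step. With $h=\sqrt{nD}$ this gives approximate distances within the first bound of Theorem 1.1. Exact distances follow from $O(\log^2n)$ such computations. So the task is to find the hubs.

### 2.1 Our Hub Set Algorithm

Suppose first that the graph is acyclic and that a topological order is known. Cut the order into blocks, and merge $\lambda$ consecutive blocks at each level. We compute sets $H_0\supseteq H_1\supseteq\cdots$ of candidate hubs, where $H_0$ contains every vertex. For a length bound $L$ and thresholds $h_i$ that grow roughly like $\lambda^i$, we maintain two invariants.

**Invariant 1:** Any $x$ consecutive vertices include at most $x/\lambda^i+O(\log n)$ vertices of $H_i$.

**Invariant 2:** If $a$ and $b$ lie in the same level-$i$ block, and some shortest $a$–$b$ path has length at most $L$ and at least $h_i$ vertices, then some shortest $a$–$b$ path meets $H_i$.

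Blocks grow at the same rate as the candidates thin out. Each block therefore has few candidates, and we can search from all of them, in all blocks at once, to choose $H_{i+1}$.

A general graph has no topological order. We replace it by an ordered list of small overlapping pieces, such that each short path either moves forward through the list or passes close to one of a few *centers*. To build the list we must split a vertex set in a balanced way, or else find a center that is close to half of it.

This is where random sampling would normally enter. A fixed choice of vertices may consist entirely of vertices that reach everything and are reached from almost nothing. Balls around such vertices give no balanced split.

We therefore shrink the set of possible centers gradually. At each step we keep an arbitrary $1/\lambda$ fraction of the current set. We then test whether flow from the kept vertices can spread over the current set along short paths, in both directions. A failed test yields a balanced cut. If every test succeeds, the last remaining vertex has a large in-ball and a large out-ball. It is essential that a test with radius $r$ takes only $\tilde O(r)$ rounds of local communication, since $r$ is at least about $\sqrt n$.

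## 3 The Hub Set Algorithm

We will run the algorithm both on the input graph and on a graph whose vertices are hubs. An *instance* $\Gamma$ is a digraph on $\nu\le n$ of the nodes, with polynomially bounded integer weights, in which each edge is known to both of its ends. It is *direct* if its edges are network links. Otherwise we call it an *overlay*. For $k,L\ge1$ define
$$\mathrm{cost}(k,L)=\begin{cases}k+L+D&\text{for a direct instance,}\\ (k+L)\nu+LD&\text{for an overlay.}\end{cases}$$

**Table 1: Notation**

| Symbol | Meaning |
|---|---|
| $h$ | integer parameter, $1\le h\le\nu$ |
| $\sigma$ | $h+\lceil\nu/h\rceil$, the maximum size of a piece |
| $q$ | $\lceil\log_\lambda n\rceil$ |
| $\beta$ | $640^{-q}/(40\lambda)$, so that $1/\beta=O^*(1)$ |
| $\ell$ | positive integer edge lengths (rounded weights) |
| $d(S,T)$ | least distance from a vertex of $S$ to a vertex of $T$ |
| $\mathrm{Out}_r(Y)$, $\mathrm{In}_r(Y)$ | $\{v:d(Y,v)\le r\}$ and $\{v:d(v,Y)\le r\}$ |

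All communication uses three primitives.

- In an *exchange*, each vertex sends one word to all its in- and out-neighbors.
- In a *sum*, each vertex holds a polynomially bounded integer, and all nodes learn the total. When the integers indicate a subset, each member also learns its rank in the subset.
- A *$(k,L)$-search* runs in a graph with positive integer lengths that has $O(\lambda)$ copies of each vertex of $\Gamma$. Its edges join copies of equal or adjacent vertices and are known to both ends. The graph is partitioned into parts with at most $k$ sources each. Every copy learns its distance, within its part, from each source of that part, if this distance is at most $L$.

**Lemma 3.1.** *Each of the following takes $O^*(\mathrm{cost}(k,L))$ rounds: $L$ exchanges; $k$ simultaneous sums; one $(k,L)$-search.*

The proof is standard and is given in Appendix A.1. Since lengths are positive integers, the sets $\mathrm{Out}_r(Y)$ and $\mathrm{In}_r(Y)$ can be found with $O(r)$ Bellman–Ford exchanges. In Sections 3.1–3.3, distances refer to $\ell$.

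### 3.1 Finding a Balanced Cut or a Center

Fix a nonempty vertex set $U$. In this subsection, edges and distances are those of the induced graph $\Gamma[U]$.

Suppose edges have costs $c_e\in[0,1]$, and vertices have supplies $a_v$ and capacities $b_v$ in $[0,160]$. For a flow $f$ on the edges and a vector $y$ on the vertices, let
$$x_v(f)=a_v+f^{\rm in}(v)-b_v-f^{\rm out}(v),\qquad \Lambda(f,y)=c\cdot f+y\cdot x(f).$$
Here $f^{\rm in}(v)$ and $f^{\rm out}(v)$ are the total flows into and out of $v$.

**Lemma 3.2.** *For any $r\ge1$, with $O(r\log^2n)$ exchanges we can compute $\bar f$ and $\bar y$ with entries in $[0,1]$ such that*
$$\Lambda(\bar f,y)\le\Lambda(f,\bar y)+1/20$$
*for all $f,y$ with entries in $[0,1]$ and $\|f\|_1\le r$. Each vertex knows its own entry of $\bar y$ and the entries of $\bar f$ on its edges.*

The proof is in Appendix A.2. We now turn this into the test described in the overview.

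**Lemma 3.3.** *Let $\emptyset\ne X'\subseteq X\subseteq U$, and let $r$ be a polynomially bounded positive integer. With $O(r\log^2n)$ exchanges and $O(1)$ sums we can find one of the following.*

*(a) A set $X''\subseteq X'$ with $|X''|\ge\frac34|X'|$ such that every $Y\subseteq X''$ satisfies*
$$\frac{|X\cap\mathrm{Out}_r(Y)|}{|X|}\ge\frac{|Y|}{320\,|X'|}.$$

*(b) Sets $S\subseteq X'$ and $T\subseteq X$ with $|S|\ge|X'|/40$, $|T|\ge|X|/2$ and $d(S,T)>r/80$.*

*Proof.* Discard the edges longer than $r$, which does not affect distances up to $r$. Let $c_e=\ell(e)/r$. Let $a_v=1/|X'|$ on $X'$ and $b_v=160/|X|$ on $X$, and let both be zero elsewhere. Apply Lemma 3.2, and put
$$\mathrm{loss}=\max_y\Lambda(\bar f,y)=c\cdot\bar f+\sum_v\max\{x_v(\bar f),0\}.$$

The flow $\bar f$ defines a random walk, whose probabilities we will compute deterministically. Let $\tau_v=\max\{a_v+\bar f^{\rm in}(v),\,b_v+\bar f^{\rm out}(v)\}$. The walk starts according to the distribution $a$. At a vertex $v$ it follows an outgoing edge $e$ with probability $\bar f_e/\tau_v$ and is *absorbed* with probability $b_v/\tau_v$. With the remaining probability $\max\{x_v(\bar f),0\}/\tau_v$ it is *dropped*. Vertices with $\tau_v=0$ are never visited.

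The expected number of visits to $v$ in the first $j$ steps is at most $\tau_v$. Indeed, if this holds for $j$, then the expectation for $j+1$ is at most $a_v+\bar f^{\rm in}(v)\le\tau_v$. It follows that:

- the walk is absorbed at $v$ with probability at most $b_v$;
- it is dropped with probability at most $\sum_v\max\{x_v(\bar f),0\}$;
- its expected length is at most $r\,(c\cdot\bar f)$.

Say that the walk *succeeds* if it is absorbed after traveling length at most $r$. By Markov's inequality, it fails with probability at most $\mathrm{loss}$.

Let $\pi_v(j)$ be the probability that a walk started at $v$ is absorbed within length $j$. Then $\pi_v(j)=0$ for $j<0$, and otherwise
$$\pi_v(j)=\frac{b_v}{\tau_v}+\sum_{e=(v,u)}\frac{\bar f_e}{\tau_v}\,\pi_u(j-\ell(e)).$$
Evaluate this for $j=0,\dots,r$ with $r+1$ exchanges, rounding down to multiples of $1/(10r+10)$. This underestimates $\pi_v(r)$ by at most $1/10$. Let $X''$ consist of the vertices of $X'$ whose estimate is at least $1/2$.

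Suppose $|X''|\ge\frac34|X'|$, and let $Y\subseteq X''$. The walk starts in $Y$ and succeeds with probability at least $|Y|/(2|X'|)$. In that event it is absorbed in $\mathrm{Out}_r(Y)$, which has probability at most $160|X\cap\mathrm{Out}_r(Y)|/|X|$. This gives (a).

Otherwise more than a quarter of the vertices of $X'$ have $\pi_v(r)<3/5$, so $\mathrm{loss}>1/10$. Compute
$$T=\{v\in X:\bar y_v\le1/80\},\qquad S=\{v\in X':d(v,T)>r/80\}.$$
Let $f$ send $a_v$ units from each $v\in X'\setminus S$ along a shortest path to $T$. Its entries are at most 1, and it has $\|f\|_1\le r$ and $c\cdot f\le1/80$. By Lemma 3.2,
$$\frac1{20}<\Lambda(f,\bar y)\le\frac1{80}+\frac1{80}+\frac{|S|}{|X'|}-b\cdot\bar y.$$
Hence $|S|>|X'|/40$ and $b\cdot\bar y<1$. Since $b\cdot\bar y\ge2|X\setminus T|/|X|$, we obtain (b). ∎

**Algorithm 1: SPLIT$(U,\Theta)$**

1. Set $X_0=U$ and $\rho_0=0$.
2. For $i=0,\dots,q-1$:
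   - Let $X'$ be the $\lceil|X_i|/\lambda\rceil$ vertices of lowest rank in $X_i$. Set $r_i=80(2\rho_i+\Theta)$ and $\rho_{i+1}=\rho_i+r_i$.
   - Apply Lemma 3.3 to $(X',X_i,r_i)$, once in $\Gamma[U]$ and once in its reverse.
   - If either call has outcome (b), name its two sets $S,T$ so that $d(S,T)>r_i/80$ in $\Gamma[U]$. Return the cut $(\mathrm{Out}_{\rho_i}(S),\mathrm{In}_{\rho_i}(T))$.
   - Otherwise let $X_{i+1}$ be the intersection of the two sets $X''$.
3. Let $X_q=\{z\}$ and $\rho=\rho_q$.
4. If $|\mathrm{Out}_{\rho+\Theta}(z)|\le\frac34|U|$, return the cut $(\mathrm{Out}_\rho(z),\,U\setminus\mathrm{Out}_{\rho+\Theta}(z))$.
5. If $|\mathrm{In}_{\rho+\Theta}(z)|\le\frac34|U|$, return the cut $(U\setminus\mathrm{In}_{\rho+\Theta}(z),\,\mathrm{In}_\rho(z))$.
6. Return the center $z$ and the *core* $\mathrm{Out}_{\rho+\Theta}(z)\cap\mathrm{In}_{\rho+\Theta}(z)$.

**Lemma 3.4.** *For a polynomially bounded positive integer $\Theta$, Algorithm 1 uses $O^*(\Theta)$ exchanges and $O(q)$ sums. It returns one of the following.*

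*(a) A cut $(A,A')$ with $|A|,|A'|\ge\beta|U|$ and $d(A,A')>\Theta$.*

*(b) A center $z$ and a core of at least $|U|/2$ vertices $v$, each with $d(z,v),d(v,z)\le161^q\Theta$.*

*Proof.* We have $2\rho_i+\Theta=161^i\Theta$, which gives the cost and the radius of the core. In each iteration $|X'|/2\le|X_{i+1}|\le\lceil|X_i|/\lambda\rceil$, so $X_q$ is indeed a single vertex.

We claim that every $Y\subseteq X_i$ satisfies
$$\min\{|\mathrm{Out}_{\rho_i}(Y)|,\ |\mathrm{In}_{\rho_i}(Y)|\}\ \ge\ 640^{-i}\,\frac{|Y|}{|X_i|}\,|U|.\tag{1}$$
This is clear for $i=0$. For $Y\subseteq X_{i+1}$, let $Y'=X_i\cap\mathrm{Out}_{r_i}(Y)$. Lemma 3.3(a) gives
$$\frac{|Y'|}{|X_i|}\ge\frac{|Y|}{320|X'|}\ge\frac{|Y|}{640|X_{i+1}|}.$$
Now apply (1) to $Y'$ and use $\mathrm{Out}_{\rho_i}(Y')\subseteq\mathrm{Out}_{\rho_{i+1}}(Y)$. The argument for in-balls is symmetric, so the claim follows.

If Step 2 returns a cut, then $S$ and $T$ are subsets of $X_i$ of size at least $|X_i|/(40\lambda)$. By (1), both sides of the cut have at least $\beta|U|$ vertices. The distance between the sides exceeds $r_i/80-2\rho_i=\Theta$.

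In Steps 4 and 5, one side has at least $640^{-q}|U|$ vertices by (1), and the other has at least $|U|/4$. The triangle inequality gives the distance bound. In Step 6, the core is the intersection of two sets larger than $\frac34|U|$. ∎

### 3.2 Covering Short Walks by Ordered Pieces

We now apply Algorithm 1 repeatedly. The overlapping split below follows [HJS25]. In the distributed setting we must also bound the number of sets containing any one vertex, since this number multiplies the load on its links.

**Lemma 3.5.** *For a polynomially bounded positive integer $L$, in $O^*(\mathrm{cost}(\sigma,L))$ rounds we can compute $O^*(\nu/h)$ centers and a list of $O^*(\sigma)$ pieces $U_1,U_2,\dots$ with the following properties.*

*(i) Each piece has at most $\sigma$ vertices, the piece sizes add up to at most $3\nu$, and each vertex lies in at most $3\lambda$ pieces.*

*(ii) Every walk of length at most $L$ either contains a vertex at distance $O^*(L)$ both to and from some center, or is* monotone: *its successive vertices can be assigned to pieces containing them, with non-decreasing indices.*

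*Proof.* Let $\kappa=\lceil\beta^{-1}\ln n\rceil$ and $J=p\lambda\kappa$. Start with the list consisting of the whole vertex set, and perform $\kappa$ stages. In each stage, run SPLIT$(U,JL)$ simultaneously on all sets $U$ in the list with $|U|>\sigma$.

If the call returns a center, record it and delete its core from $U$. If it returns a cut $(A,A')$, choose $j\in\{0,\dots,J-1\}$ as described below, and replace $U$ by the two sets
$$U^-=\{v\in U:d(A,v)>jL\},\qquad U^+=\{v\in U:d(A,v)\le(j+1)L\},$$
in this order. These distances are measured in $\Gamma[U]$.

The set $U^-$ misses $A$, and $U^+$ misses $A'$. So in every case each new set has at most $(1-\beta)|U|$ vertices. After $\kappa$ stages all sets have size at most $\sigma$.

Let $\mu(v)$ be the number of sets containing $v$ at the start of a stage. We choose $j$ to minimize $\sum_{v\in U^-\cap U^+}\mu(v)^{p-1}$. The $J$ possible overlaps are disjoint, so the minimum is at most $J^{-1}\sum_{v\in U}\mu(v)^{p-1}$.

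Let $o(v)\le\mu(v)$ be the number of chosen overlaps containing $v$. Summing over all sets $U$ gives $\sum_v o(v)\mu(v)^{p-1}\le J^{-1}\sum_v\mu(v)^p$. Also,
$$(\mu+o)^p-\mu^p\le p(2\mu)^{p-1}o\le p\lambda\,\mu^{p-1}o.$$
Thus a stage multiplies $\sum_v\mu(v)^p$ by at most $1+1/\kappa$, and this sum never exceeds $3\nu$. Since $(3n)^{1/p}\le3\lambda$, property (i) follows. Its last two bounds hold in every stage.

Each stage therefore processes at most $3\nu/\sigma\le3\min\{\sigma,\nu/h\}$ sets. This bounds the numbers of centers and pieces. A stage uses $O^*(L)$ exchanges, including the factor $3\lambda$ for vertices that serve several sets. It also uses $O^*(1)$ batches of $O^*(\sigma)$ simultaneous sums. Lemma 3.1 gives the round bound.

For (ii), we maintain a non-decreasing assignment of the walk to the sets in the list. The vertices assigned to a set $U$ form a subwalk in $\Gamma[U]$ of length at most $L$. If one of them is deleted with a core, the first alternative holds.

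If $U$ is cut, find the first vertex $v$ of the subwalk with $d(A,v)\le jL$. Assign the vertices before $v$ to $U^-$; if there is no such $v$, assign all of them to $U^-$. The vertex $v$ and all later vertices are within distance $(j+1)L$ of $A$, so we can assign them to $U^+$. ∎

### 3.3 Thinning the Candidate Hubs

Define the *lifted graph* $\Gamma'$ as follows. It has a vertex $(v,j)$ for each $v\in U_j$. It has an edge of length $\ell(u,v)$ from $(u,i)$ to $(v,j)$ whenever $(u,v)$ is an edge of $\Gamma$ and $i\le j$. Monotone walks of $\Gamma$ lift to $\Gamma'$, and walks of $\Gamma'$ project to $\Gamma$, with their lengths preserved.

Using ranks, number the $N\le3\nu$ vertices of $\Gamma'$ from $0$ to $N-1$, piece by piece. A nonempty piece whose first number is $x$ belongs to the *level-$i$ block* with index $\lfloor x/(\sigma\lambda^i)\rfloor$. The following facts are immediate.

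**Observation 3.6.** *A level-$i$ block is an interval of at most $2\sigma\lambda^i$ numbers. A level-$(i+1)$ block is a union of at most $\lambda$ level-$i$ blocks. A path of $\Gamma'$ that leaves a block never returns to it.*

Let $m=\lceil2\log(3n)\rceil+1$, and let $g$ be a prime in $[m\lambda,2m\lambda]$. Put $h_i=(5g)^i$ and $t=\lceil\log_\lambda(3h)\rceil$. Then $h_t\le(10m)^t\cdot3h\lambda=O^*(h)$. There is only one level-$t$ block, because $\sigma\lambda^t\ge3\nu$.

Every node will know $H_i$ as a set of numbers. We define $g^5$ subsets of $H_i$, called *classes*. Write the rank of an element of $H_i$, counted from zero, as $g\alpha+j$ with $0\le j<g$. We call $\alpha$ its *group*. Let $P_\alpha$ be the polynomial over $\mathbb F_g$ whose coefficients are the binary digits of $\alpha$. The class indexed by $(\xi_1,\xi_2,c_0,c_1,c_2)\in\mathbb F_g^5$ consists of the elements with
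$$j=c_0+c_1P_\alpha(\xi_1)+c_2P_\alpha(\xi_2).$$
A class contains at most one element of each group.

**Lemma 3.7.** *Any set of $4g$ elements of $H_i$ meets at least half of the classes.*

*Proof.* Choose a class uniformly at random. Each element is included with probability $1/g$, and two elements of the same group are never both included.

Consider elements of different groups. Their polynomials agree at both $\xi_1$ and $\xi_2$ with probability at most $(\log n/g)^2$. When they do not, the two inclusions are independent. So both elements are included with probability at most $g^{-2}(1+\log^2n/g)$.

The number of included elements thus has mean 4 and variance at most $4+16\log^2n/g\le8$. By Chebyshev's inequality, it is zero with probability at most $1/2$. ∎

Say that a class *serves* a pair $(a,b)$ if $d_{\Gamma'}(a,b)\le L$ and some shortest $a$–$b$ path meets the class.

**Algorithm 2: THIN$(\Gamma',L)$**

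1. Set $H_0=\{0,\dots,N-1\}$.
2. For $i=0,\dots,t-1$:
   - For all $a,b\in H_i$ in the same level-$(i+1)$ block, let $b$ learn which classes serve $(a,b)$. Call the pair *required* if at least half of the classes serve it.
   - Repeat $m$ times: choose a class that serves the most required pairs not served by a class chosen earlier in this iteration.
   - Let $H_{i+1}$ be the union of the chosen classes.
3. Return $H_t$.

**Lemma 3.8.** *Algorithm 2 takes $O^*(\mathrm{cost}(\sigma,L))$ rounds, and $|H_t|=O^*(\nu/h)$. If a shortest path of $\Gamma'$ has length at most $L$ and at least $h_t$ vertices, then some shortest path with the same ends meets $H_t$.*

*Proof.* We first prove Invariant 1, with additive term $4m$. It is trivial for $i=0$. An interval containing $y$ elements of $H_i$ meets at most $y/g+2$ groups. It therefore contains at most $m(y/g+2)\le y/\lambda+2m$ elements of $H_{i+1}$, and the invariant follows by induction. In particular, $|H_t|\le\nu/h+4m$, and a level-$(i+1)$ block contains $O^*(\sigma)$ elements of $H_i$.

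Next we bound the rounds. One search, with the level-$(i+1)$ blocks as its parts, finds the distances between the pairs in Step 2. To test a class, take two layers of $\Gamma'$. At each vertex of the class, add an edge of length 1 from the first layer to the second. A search from the first layer, with length bound $L+1$, then gives each shortest distance through the class, plus 1. There are $g^5=O^*(1)$ classes, and each greedy choice takes $g^5$ sums. Lemma 3.1 now gives the bound.

Every required pair is served by at least half of the classes. Each greedy choice therefore at least halves the number of unserved required pairs. Since $N^2<2^m$, every required pair is served by a chosen class.

Finally we prove Invariant 2, which is trivial for $i=0$. Consider a shortest path in a level-$(i+1)$ block, with length at most $L$ and at least $5gh_i$ vertices. By Observation 3.6 it consists of at most $\lambda$ subpaths, each inside a level-$i$ block. It therefore contains at least $5g-\lambda\ge4g$ disjoint subpaths of $h_i$ vertices, each inside a level-$i$ block.

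By induction, replace each of these subpaths by an equally short path that meets $H_i$. The resulting walk is still shortest. Since lengths are positive, it is a simple path, so it contains $4g$ *distinct* elements of $H_i$.

Let $a$ and $b$ be the first and last of these elements. Every class containing one of the $4g$ elements serves $(a,b)$. By Lemma 3.7 the pair is required, so some shortest $a$–$b$ path meets $H_{i+1}$. Substituting this path proves Invariant 2 for $i+1$. The case $i=t$ is the last statement of the lemma. ∎

### 3.4 Correctness of the Hub Set Algorithm

We return to an instance with positive integer weights $w\le W$. Rounding may make a path with few edges look shorter than the true shortest path, so there are two outcomes to consider. Let $\bar h=2h_t$, and call a walk with exactly $\bar h$ edges a *segment*.

**Lemma 3.9.** *There is an integer $\gamma=O^*(1)$, depending only on $n$, with the following property. Let $r$ and $1/\delta$ be polynomially bounded positive integers. In $O^*(\mathrm{cost}(\sigma,h/\delta))$ rounds we can compute a set $Z_r$ of $O^*(\nu/h)$ vertices such that every segment $\Pi$ of weight at most $r$ has a replacement, with the same ends, of one of two types:*

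*(a) a walk with at most $\bar h/2$ edges and weight at most $w(\Pi)+\delta r$;*

*(b) a walk through $Z_r$ with at most $\gamma\bar h/\delta$ edges and weight at most $\gamma r$.*

*Proof.* Let $u=\delta r/\bar h$, $\ell(e)=\lceil w(e)/u\rceil$ and $L=\bar h/\delta+\bar h$. Apply Lemmas 3.5 and 3.8, and let $Z_r$ consist of the centers and the projection of $H_t$.

We have $u\,\ell(\Pi)\le w(\Pi)+\delta r\le uL$, so Lemma 3.5(ii) applies to $\Pi$. A walk of length $x$ has at most $x$ edges and weight at most $ux$. Since $uL\le2r$, any walk through $Z_r$ of length $O^*(L)$ has type (b), for a suitable $\gamma$.

If $\Pi$ passes close to a center, a detour to the center and back gives such a walk. Otherwise, lift $\Pi$ to $\Gamma'$ and take a shortest path between the ends of the lift. If this path has fewer than $h_t$ vertices, its projection has type (a). If not, Lemma 3.8 gives a walk of type (b). ∎

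**Lemma 3.10.** *For an instance with positive weights and $1/n\le\epsilon\le1$, an $(O^*(h/\epsilon),\epsilon)$-hub set of size $O^*(\nu/h)$ can be computed in $O^*(\mathrm{cost}(\sigma,h/\epsilon))$ rounds.*

*Proof.* Let $j=\lceil\log_{4/3}n\rceil$, $\delta=1/\lceil8j/\epsilon\rceil$ and $M=\gamma/\delta$. Output the union $Z$ of the sets $Z_r$ over all powers of two $1\le r\le4\bar hW$. The size and round bounds follow from Lemma 3.9. The rest of the proof shows that the required walks exist.

Call a sequence of $M$ consecutive segments a *chunk*. For a chunk of weight $\omega$, let $r$ be the power of two in $[2\omega/M,4\omega/M)$. At least half of its segments have weight at most $r$. We modify the chunk in one of two ways.

- If one of these segments has a replacement of type (b), make that single replacement and call the chunk *closed*. It now contains a hub and has at most $2M\bar h$ edges. Its weight has grown by at most $\gamma r\le4\delta\omega$.
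- Otherwise, replace all of these segments by walks of type (a). The number of edges drops by at least a quarter. The weight grows by at most $M\delta r\le4\delta\omega$.

Start with any shortest path, regarded as a single *open stretch*. In one pass, divide each open stretch into chunks and a remainder of fewer than $M\bar h$ edges, and modify every chunk. The maximal parts outside closed chunks are the new open stretches.

A pass multiplies the total weight by at most $1+4\delta$. If the open stretches had at most $x$ edges each before the pass, they have at most $\frac34x+M\bar h$ edges each afterwards.

After $j$ passes, each open stretch has at most $4M\bar h+1$ edges, and the weight has grown by a factor of at most $(1+4\delta)^j\le1+\epsilon$. Cut the walk at one hub in each closed chunk. Every resulting subwalk has at most $9M\bar h=O^*(h/\epsilon)$ edges. ∎

Applied to a direct instance, Lemma 3.10 establishes Theorem 1.2.

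## 4 The SSSP Algorithm

In a *labeled* instance, each vertex has a label $\iota(v)$, which is either a polynomially bounded non-negative integer or $\infty$. Let $d_\iota(v)=\min_u(\iota(u)+d(u,v))$. An *$\alpha$-solution* gives each vertex an integer (or $\infty$) between $d_\iota(v)$ and $\alpha\,d_\iota(v)$. Below, $1/n\le\epsilon\le1$.

**Lemma 4.1.** *Suppose the weights are positive and there are $k$ sources. In $O^*(\mathrm{cost}(k,B/\epsilon))$ rounds, each vertex $v$ can learn, for each source $x$, an integer (or infinite) estimate $e(x,v)\ge d(x,v)$. The estimate is at most $1+\epsilon$ times the weight of every $x$–$v$ walk with at most $B$ edges.*

*Proof.* For each power of two $1\le r\le BW$, let $u=\epsilon r/B$, and run a $(k,\lceil3B/\epsilon\rceil)$-search with lengths $\lceil w/u\rceil$. Multiply each distance found by $u$, take the minimum over $r$, and round down. A walk with at most $B$ edges and weight in $[r,2r)$ is within the length bound at scale $r$, and rounding adds at most $\epsilon r$ to its weight. ∎

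**Lemma 4.2.** *A labeled instance with positive weights can be reduced to a labeled overlay with positive weights and $O^*(\nu/h)$ vertices, so that an $\alpha$-solution of the overlay yields an $\alpha(1+\epsilon)^2$-solution of the instance. The reduction takes $O^*(\mathrm{cost}(\sigma,h/\epsilon^2))$ rounds.*

*Proof.* Compute a $(B,\epsilon)$-hub set $Z$ by Lemma 3.10. The overlay has vertex set $Z$, and its edge weights are the finite estimates $e(z,z')$ of Lemma 4.1, for $z\ne z'$. Running the same searches in the reversed graph lets $z$ learn the same value as $z'$. The overlay labels are obtained from $\iota$ by $B$ Bellman–Ford exchanges.

Given an $\alpha$-solution of the overlay, lower the label of each hub to its solution value if that value is smaller. Then run $B$ more Bellman–Ford exchanges in the instance. No value ever falls below $d_\iota$.

For the upper bound, let $u$ attain $d_\iota(v)$, and take the $u$–$v$ walk promised by the hub set. The overlay labels account for its first subwalk, the overlay edges for its middle subwalks, and the final exchanges for its last subwalk. If there is only one subwalk, the final exchanges suffice. So the value at $v$ is at most $\alpha(1+\epsilon)^2d_\iota(v)$. ∎

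**Lemma 4.3.** *For $\epsilon=1/\Theta(\log n)$, a $(1+\epsilon)$-solution of a labeled direct instance with non-negative weights can be computed within either bound of Theorem 1.1.*

*Proof.* It suffices to obtain a $(1+O(\epsilon))$-solution. We first remove zero weights. Let $Q=\lceil2n/\epsilon\rceil$, and use the weights $Qw+1$ and the labels $Q\iota$. The new labeled distances lie in $[Qd_\iota,Qd_\iota+n)$. Dividing a $(1+\epsilon)$-solution by $Q$ and rounding down gives a $(1+2\epsilon)$-solution of the original instance. In particular, it gives 0 where $d_\iota=0$.

An overlay with $K$ vertices can be solved exactly in two ways. Dijkstra's algorithm, with each minimum found over the BFS tree, takes $O(KD)$ rounds. Broadcasting the whole overlay takes $O(K^2+D)$ rounds.

For bound (i), apply Lemma 4.2 with $h=\Theta(\sqrt{nD})$ and run Dijkstra's algorithm on the overlay. The total is $O^*(h+n/h+D+nD/h)=O^*(\sqrt{nD})$ rounds.

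For bound (ii), apply Lemma 4.2 with $h=\Theta(n^{3/5}+\sqrt nD^{1/4})$. This takes $O^*(h+D)$ rounds and leaves $K=O^*(n/h)$ vertices. If $K\ge1$, apply the lemma again, to the overlay, with parameter $h'=\lceil K/\sqrt{K+D}\,\rceil$. The second reduction takes
$$O^*\big((h'+K/h')K+h'D\big)=O^*\big(K\sqrt{K+D}+D\big)=O^*\big(n^{3/5}+\sqrt nD^{1/4}+D\big)$$
rounds. The second overlay has $O^*(\sqrt{K+D})$ vertices, so we can broadcast it in $O^*(K+D)$ rounds. ∎

The last step is the reduction of [CF23, RHM+23]. Appendix A.3 proves it in the form we need.

**Lemma 4.4.** *Exact SSSP reduces deterministically to computing $(1+\epsilon)$-solutions of $O(\log^2n)$ labeled direct instances with non-negative weights, where $\epsilon=1/\Theta(\log n)$. The reduction uses $O(1)$ further rounds per instance.*

*Proof of Theorem 1.1.* Apply Lemmas 4.3 and 4.4 to the weights $nw+1$. Dividing the resulting distances by $n$ and rounding down gives the distances under $w$. The modified weights are positive, so we obtain a shortest path tree by letting each reachable vertex other than the source choose any incoming edge that is tight under them. ∎

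*Proof of Corollary 1.3.* Remove zero weights as in Lemma 4.3. Theorem 1.2 with $h=\lceil\sqrt{nk}\,\rceil$ gives $K=O^*(\sqrt{n/k})$ hubs. Apply Lemma 4.1 from all sources and hubs, and broadcast the $(k+K)K$ estimates held by the hubs. For $k\ge n^{1/3}$, all of this takes $O^*(\sqrt{nk}+D)$ rounds. Each vertex combines the broadcast estimates with its own to obtain $(1+O(\epsilon))$-approximate distances from all sources. Rescaling $\epsilon$ completes the proof. ∎

## 5 Conclusion

We have shown that exact SSSP can be solved deterministically in a sublinear number of rounds whenever $D\le n^{1-\Omega(1)}$. When $D=n^{o(1)}$ or $D\ge n^{2/3}$, our bounds are within an $n^{o(1)}$ factor of the $\tilde\Omega(\sqrt n+D)$ lower bound for randomized algorithms.

It remains open whether the $2^{O(\sqrt{\log n\log\log n})}$ overhead can be made polylogarithmic, and whether a deterministic algorithm can match the randomized $n^{2/5+o(1)}D^{2/5}$ term for intermediate $D$. It would also be interesting to make Corollary 1.3 exact. The reduction in Lemma 4.4 gives each source its own edge weights, so this leads back to the question raised in [AR18] of pipelining searches whose weights depend on the source.

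## A Appendix: Remaining Proofs

### A.1 Establishing the Cost of the Primitives

*Proof of Lemma 3.1.* A pipelined convergecast and broadcast on the BFS tree compute $k$ sums in $O(k+D)$ rounds. Passing offsets down the tree gives the ranks within the same bound. An exchange takes one round in a direct instance, and $O(\nu+D)$ rounds of broadcasting in an overlay.

For a search in an overlay, proceed in steps $j=0,\dots,L$. In step $j$, each copy broadcasts the sources at distance exactly $j$ from which it has been reached. There are $O(\lambda k\nu)$ words in total, and each step adds $O(D)$ rounds.

For a direct instance we use the rule of [LP13]. Each copy keeps its best pair (distance, source) for each source. In every step it sends the lexicographically smallest of these pairs that it has not yet sent. Call a pair *correct* if its distance is the true one.

We claim that if $(d,x)$ is the $j$-th smallest correct pair for $v$, then $v$ sends it by step $d+j$. The proof is by induction on $(d,x)$, and the case $v=x$ is clear.

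Let $u$ precede $v$ on a shortest path from $x$. Then $d(x,u)\le d-1$, and every source that precedes $x$ at $u$ also precedes $x$ at $v$. So $v$ holds $(d,x)$ after step $d+j-1$. By that time $v$ has also sent its $j-1$ smaller correct pairs. Since estimates are never too small, it holds no other pair smaller than $(d,x)$. This proves the claim.

Thus $k+L$ steps suffice, and each step takes $O(\lambda)$ rounds. ∎

### A.2 Establishing the Flow Guarantee

*Proof of Lemma 3.2.* Points $z=(f,y)$ range over the box in which all entries lie in $[0,1]$. With the convention $0\ln0=0$, define
$$R(f,y)=\frac1n\sum_vy_v^2+\sum_{e=(u,v)}f_e\big(y_u^2+y_v^2+18\ln(n^2f_e)-18\big).$$
There are at most $n^2$ edges, and each contributes at least $-18/n^2$, so $R\ge-18$. If $\|f\|_1\le r$, then $R(f,y)\le1+r(2+36\ln n)$.

For $z'=(f',y')$, let $\mathrm{gap}(z;z')=\Lambda(f,y')-\Lambda(f',y)$. Note that $\mathrm{gap}(z;z)=0$. We generate points $z^t=(f^t,y^t)$ for $t=1,2,\dots$, and write
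$$F_t(z)=R(z)+\sum_{i\le t}\mathrm{gap}(z;z^i).$$
The point $z^t$ will approximate a point $z^*$ that minimizes $F_{t-1}(\cdot)+\mathrm{gap}(\cdot\,;z^*)$. We first show that such a point exists and can be found locally.

**One step.** Fix $t$. For an edge $e=(u,v)$ and a vertex $v$, let
$$P_e=\sum_{i<t}(c_e+y^i_v-y^i_u),\qquad Q_v=\sum_{i<t}x_v(f^i),\qquad \mathrm{load}_v(f)=\frac1n+f^{\rm in}(v)+f^{\rm out}(v).$$
The function $F_{t-1}(z)+\mathrm{gap}(z;z')$ is strictly convex in $f$ for fixed $y$, and strictly convex in $y$ for fixed $f$. Differentiating gives the two partial minimizers
$$\mathsf f_e(y,y')=\min\Big\{1,\ n^{-2}\exp\Big(-\frac{P_e+c_e+y'_v-y'_u+y_u^2+y_v^2}{18}\Big)\Big\},$$
$$\mathsf y_v(f,f')=\mathrm{clip}\Big(\frac{Q_v+x_v(f')}{2\,\mathrm{load}_v(f)}\Big),$$
where clip is the projection onto $[0,1]$.

All Lipschitz constants below refer to the maximum norm. The map $(y,y')\mapsto\ln\mathsf f(y,y')$ has Lipschitz constant at most $6/18=1/3$.

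Now let $\ln f$ move at speed at most 1, with $f'$ either fixed or equal to $f$. Then both $x_v(f')$ and $\mathrm{load}_v(f)$ change at rate at most $\mathrm{load}_v(f)$. While the argument of clip lies in $[0,1]$, it therefore changes at rate at most $1/2+1$. Outside this range the clipped value is constant. So in both cases $\mathsf y$ is $3/2$-Lipschitz as a function of $\ln f$.

It follows that $\Phi(y)=\mathsf y(\mathsf f(y,y),\mathsf f(y,y))$ is a contraction with factor $1/2$. Let $y^*$ be its fixed point, and put $f^*=\mathsf f(y^*,y^*)$ and $z^*=(f^*,y^*)$.

By compactness, $F_{t-1}(\cdot)+\mathrm{gap}(\cdot\,;z^*)$ has a minimizer $(\hat f,\hat y)$. It satisfies $\hat f=\mathsf f(\hat y,y^*)$ and $\hat y=\mathsf y(\hat f,f^*)$. Hence $\hat y$ is a fixed point of the map $y\mapsto\mathsf y(\mathsf f(y,y^*),f^*)$. This map is also a contraction, and it fixes $y^*$. So the minimizer is $z^*$, as required.

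Evaluating $\Phi$ takes one exchange, because a vertex needs only the $y$-values of its neighbors and the quantities $P_e,Q_v$, which it stores. Iterate $\Phi$ for $O(\log n)$ steps, rounding down to multiples of $n^{-4}$. This gives $y^t$ within $3n^{-4}$ of $y^*$. After one more exchange, both ends of each edge compute $f^t_e$ by rounding $\mathsf f_e(y^t,y^t)$ in the same way. Then $\|z^t-z^*\|_\infty\le n^{-3}$.

**Convergence.** For every $z$, replacing $z^*$ by $z^t$ changes $\mathrm{gap}(z;\cdot)$ by $O(n^2)\cdot n^{-3}\le1/40$. Therefore
$$\min F_t\ \ge\ F_{t-1}(z^*)+\mathrm{gap}(z^*;z^*)-\tfrac1{40}\ \ge\ \min F_{t-1}-\tfrac1{40}.$$
Let $(\bar f,\bar y)$ be the average of the first $\tau$ points. Since $\Lambda$ is affine in each argument, every $(f,y)$ satisfies
$$R(f,y)+\tau\big(\Lambda(f,\bar y)-\Lambda(\bar f,y)\big)=F_\tau(f,y)\ge-18-\tau/40.$$
Taking $\tau=\lceil40(19+r(2+36\ln n))\rceil$ proves the lemma. ∎

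### A.3 Establishing Exact Distances

*Proof of Lemma 4.4.* Let $s$ be the source and let $\epsilon=1/(400\lceil\log(nW)\rceil)$. A *call* is one computation of a $(1+\epsilon)$-solution. One call identifies the vertices reachable from $s$, and we ignore all others.

We maintain an upper bound $\Delta$ on the distances from $s$, initially $nW$. When $\Delta<400$, one call gives exact distances, because its integer answers have error less than 1. For $\Delta\ge400$ we construct a non-negative integer function $\varphi$ with three properties:

- $\varphi(s)=0$;
- $\varphi(v)\le\varphi(u)+w(u,v)$ for every edge $(u,v)$;
- $\varphi(v)\ge\Delta/100$ whenever $d(s,v)>\Delta/2$.

The weights $w(u,v)+\varphi(u)-\varphi(v)$ are then non-negative, and the new distances are $d(s,v)-\varphi(v)\le0.99\Delta$. So $O(\log n)$ repetitions suffice, after which each vertex adds back its values of $\varphi$. All weights remain polynomially bounded.

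**Nested sets.** Let $P$ be the power of two in $(\Delta/16,\Delta/8]$. We build sets $A_0\subseteq A_1\subseteq\dots\subseteq A_P$ by repeated bisection. After step $i$, the sets whose indices are multiples of $P/2^i$ are defined, and any two consecutive ones $A\subseteq A'$ satisfy
$$d(A,V\setminus A')>\theta_i,\qquad\text{where }\ \theta_i=\frac{\Delta}{4(2+2\epsilon)^i}\ge\frac P{2^i}.\tag{2}$$
For step 0, let $A_0=\{s\}$, and let $A_P$ consist of the vertices whose approximate distance from $s$ is at most $\Delta/2$.

For step $i+1$, keep only the edges with both ends in the same *shell* $A'\setminus A$. Label each vertex of a shell with the least weight of an edge entering it from the corresponding set $A$. All other labels are $\infty$. One call handles all shells.

The labeled distance of a shell vertex $v$ is at least $d(A,v)$. It equals $d(A,v)$ when $d(A,v)\le\theta_i$, because by (2) a shortest path then stays in the shell after its last vertex in $A$.

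Let $A''$ consist of $A$ and the shell vertices whose estimate is at most $\theta_i/2$. Then $A''$ contains every vertex within distance $\theta_{i+1}$ of $A$. Also, every vertex of $A''$ is within distance $\theta_i/2$ of $A$, so $d(A'',V\setminus A')>\theta_i/2\ge\theta_{i+1}$. Inserting $A''$ between $A$ and $A'$ establishes (2) for $i+1$.

**The function $\varphi$.** One more call of the same kind finds the sets $M_j=\{v:d(A_{j-1},v)=0\}$ for $j=1,\dots,P$. They satisfy $A_{j-1}\subseteq M_j\subseteq A_j$. Let $\psi(v)$ be the number of sets $M_j$ that do not contain $v$, and let $\varphi=\lfloor\psi/5\rfloor$.

Clearly $\varphi(s)=0$. If $d(s,v)>\Delta/2$, then $v\notin A_P$, so $\varphi(v)=\lfloor P/5\rfloor\ge\Delta/80-1\ge\Delta/100$.

Finally, consider an edge $(u,v)$ of weight $w$ with $\psi(v)-\psi(u)=x\ge1$. For some $j$ we have $u\in M_j$ and $v\notin M_{j+x-1}$. No zero-weight edge leaves $M_j$, so $w\ge1$.

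If $x\ge3$, then $u\in A_j$ and $v\notin A_{j+x-2}$. The interval $[j,j+x-2]$ contains an aligned dyadic interval of length greater than $(x-2)/4$. Applying (2) to the two ends of that interval gives $w>(x-2)/4$.

In all cases $x\le4w+1\le5w$, and hence $\varphi(v)\le\varphi(u)+w$. The construction of $\varphi$ uses $O(\log n)$ calls, which completes the proof. ∎
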